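\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ra}{\rightarrow}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tC}{\mathsf{C}}
\newcommand{\tD}{\mathsf{D}}
\newcommand{\tE}{\mathsf{E}}
\newcommand{\tF}{\mathsf{F}}
\newcommand{\tG}{\mathsf{G}}

\theoremstyle{plain}
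\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[]{The field of definition of the canonical reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a principal $G$-bundle on a smooth projective curve over a field $K$ of characteristic $p>0$. We show that the canonical reduction of $E$ is defined over $K^{1/q}$, where $q$ is the $p$-part of the Dynkin index of $G$, and that this exponent is optimal for every reductive group $G$ and every $p$. In characteristic two, square roots therefore suffice for all $\SO(n)$-bundles, while fourth roots are needed for $\tE_7$ and $\tE_8$.
\end{abstract}

\maketitle

Let $K$ be a field of characteristic $p>0$, let $G$ be a connected reductive group over $K$, and let $E$ be a principal $G$-bundle on a smooth projective geometrically connected curve $X$ over $K$. By a theorem of K.~Behrend \cite{Be}, over the algebraic closure of $K$ the bundle $E$ has a unique {\em canonical reduction} $E_P$ to a parabolic subgroup $P$, which generalizes the Harder-Narasimhan filtration. Its field of definition $K(E)$ is a finite purely inseparable extension of $K$. We ask how inseparable this extension can be.

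\bigskip

Behrend's conjecture (\cite{Be} Conjecture 7.6) predicts that $H^0(X,E_P\times^P\mathfrak g/\mathfrak p)$ vanishes, which would force $K(E)=K$. Improving on \cite{BH}, J.~Heinloth \cite{H2} proved it for the types $\tA_n$ and $\tC_n$, for $\tB_n,\tD_n,\tG_2$ if $p>2$, for $\tF_4,\tE_6$ if $p>7$, for $\tE_7$ if $p>13$ and for $\tE_8$ if $p>31$. He also found a $\tG_2$-bundle in characteristic two with $K(E)\neq K$. C.~Pauly \cite{P} then disproved the conjecture for $\SO(n)$, $n\geq 7$, in characteristic two, and gave an $\SO(7)$-bundle over $K=k(t)$ with $K(E)=k(t^{1/2})$. For arbitrary $G$ and $p$, the stack of canonical reductions of a given type is finite and radicial over its Harder-Narasimhan stratum (\cite{S}, see also \cite{GN}), but this gives no bound on $K(E)$ in terms of $G$.

\bigskip

In this paper we find the optimal bound for all $G$ and $p$. If $G$ is simple, let $m(G)$ be the largest coefficient of the coroot of the highest root in the basis of simple coroots. In general let $m(G)$ be the maximum over the simple factors, and $1$ for a torus. Put $d(G)=\mathrm{lcm}(1,\ldots,m(G))$. For simple $G$ this is the Dynkin index of $G$ (see \cite{LS}).
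$$
\begin{array}{c|c|c|c|c|c}
G & \tA_n,\ \tC_n & \tB_n\,(n\geq3),\ \tD_n\,(n\geq4),\ \tG_2 & \tF_4,\ \tE_6 & \tE_7 & \tE_8\\ \hline
m(G) & 1&2&3&4&6\\
d(G) & 1&2&6&12&60
\end{array}
$$
Let $q$ be the largest power of $p$ dividing $d(G)$. Our main result is that
$$K(E)\subset K^{1/q}$$
for all $K$, $X$ and $E$ (Theorem \ref{bound}), and that for every $G$ over an algebraically closed field $k$ equality holds for some bundle over $K=k(t)$ (Theorem \ref{sharp}). Such a bundle exists on every curve of genus $g\geq2$ over $k$, except possibly when $q=4$ and the curve has genus $2$ and $2$-rank $0$. Thus no $\SO(n)$-bundle has a larger exponent than Pauly's example, and $p$-th roots suffice for all groups, with the exception of those having a factor $\tE_7$ or $\tE_8$ in characteristic two. The degree $[K(E):K]$, on the other hand, is unbounded as soon as $q>1$.

\bigskip

The bound comes from a weak form of Behrend's conjecture which holds in all characteristics: a non-zero infinitesimal deformation of the canonical reduction never extends over $k[t]/(t^{m(G)+1})$ (Theorem \ref{jets}). Its proof adapts the rescaling of cocycles in Heinloth's version \cite{H1} of Langton's algorithm. For the examples we take two ideas from \cite{H2} and \cite{P}: the use of direct images of line bundles under Frobenius, and the twisting of a bundle by an infinitesimal group of automorphisms.

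\bigskip

Section 1 contains preliminaries, and the bound is proved in sections 2 and 3. Section 4 describes the twisting procedure. Sections 5 and 6 construct the bundles to which it is applied in section 7.

\section{The canonical reduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Unless another field is specified, $X$ and $G$ are defined over $k$. We write $E(Y)$ for the bundle with fibre $Y$ associated to a principal bundle $E$.

\subsection{Definitions}

A rational cocharacter $\lambda$ of $G$ determines a parabolic subgroup $P_G(\lambda)=L_G(\lambda)\ltimes U_G(\lambda)$. Here $L_G(\lambda)$ is the centralizer of $\lambda$, and $\lambda$ has positive weights on $\Lie U_G(\lambda)$. A $G$-bundle is {\em semi-stable} if $\deg E_P(\Lie P)\leq0$ for all its reductions $E_P$ to parabolic subgroups. Let $L$ be a Levi subgroup of $P$. The {\em slope} of $E_P$ is the central rational cocharacter $\nu$ of $L$ such that $\langle\chi,\nu\rangle=\deg E_P(\chi)$ for all characters $\chi$ of $P$. The reduction $E_P$ is {\em canonical} if the associated $L$-bundle is semi-stable and $P=P_G(\nu)$.

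\bigskip

By \cite{Be} Theorem 7.3 and Proposition 8.2, a canonical reduction exists, and the corresponding parabolic subgroup of the group scheme $\Aut(E)$ over $X$ is unique. It is therefore preserved by all automorphisms of this group scheme. We usually regard the canonical reduction as a section $\sigma$ of $E/P\ra X$. It depends only on the bundle induced by $E$ for the adjoint group, and can be computed separately for each simple factor.

\bigskip

Suppose that $X$, $G$ and $E$ are defined over an arbitrary field $K$. The parabolic subgroups of $\Aut(E)$ are parametrized by a $K$-scheme $\Par(E)$, which is open in a Hilbert scheme. The canonical reduction of $E_{\bar K}$ is a $\bar K$-point of $\Par(E)$, fixed by $\Aut(\bar K/K)$. So the residue field $K(E)$ of the underlying closed point is finite and purely inseparable over $K$. This is the field of definition of the canonical reduction. By its {\em exponent} we mean the smallest power $p^e$ such that $K(E)^{p^e}\subset K$.

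\subsection{Change of group}

Let $G$ be simple, adjoint or simply connected, of type $\tA_{2n-1}$, $\tD_4$ or $\tE_6$, and let $\theta\neq1$ be an automorphism preserving a pinning. The reduced group of fixed points of $\theta$ is simple, and is again adjoint or simply connected respectively (see \cite{St} section 11). We call it a {\em folded subgroup}. The possible types are
$$\tC_n\subset\tA_{2n-1},\qquad \tB_3\subset\tD_4,\qquad \tG_2\subset\tD_4,\qquad \tF_4\subset\tE_6 .$$

\begin{lem}\label{subgroup}
Let $H\subset G$ be a Levi subgroup or a folded subgroup. Let $E_H$ be an $H$-bundle, whose canonical reduction $E_Q$ has slope $\nu$, and put $E_G=E_H\times^HG$. Then $E_Q\times^QP_G(\nu)$ is the canonical reduction of $E_G$, and $H/Q\ra G/P_G(\nu)$ is a closed immersion. In particular $K(E_H)=K(E_G)$ for any field $K\supset k$ and any $H$-bundle $E_H$ on $X_K$.
\end{lem}

\begin{proof}
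Let $\Theta$ be the connected centre of $H$ acting by conjugation in the first case, and the group generated by $\theta$ in the second. The $\Theta$-stable parabolic subgroups of $G$ form finitely many $H$-conjugacy classes, and each of them is of the form $P_G(\lambda)$ for a cocharacter $\lambda$ of $H$. Indeed, in the first case they contain a maximal torus of $H$. In the second case, uniqueness in the Bruhat decomposition shows that they are $H$-conjugate to standard ones. Since $H\cap P_G(\lambda)=P_H(\lambda)$ as schemes, each class is a closed subvariety $H/P_H(\lambda)$ of $G/P_G(\lambda)$.

The group $\Theta$ acts on $\Aut(E_G)$ and preserves its canonical parabolic subgroup. As $X$ is reduced and connected, the canonical reduction of $E_G$ is thus induced by a reduction of $E_H$ to some $P_H(\lambda)\subset P_G(\lambda)$. Put $L'=L_H(\lambda)$ and $L=L_G(\lambda)$. Let $E_{L'}$ and $E_L=E_{L'}\times^{L'}L$ be the Levi bundles, and let $\nu'$ be the slope of the canonical reduction of $E_{L'}$. This last reduction induces a reduction of $E_L$ to $P_L(\nu')$. The degree of the associated bundle with fibre $\Lie P_L(\nu')$ is the sum of the positive weights of $\nu'$ on $\Lie L$. Since $E_L$ is semi-stable, $\nu'$ is central in $L$. Hence $E_{L'}$ is semi-stable, and both Levi bundles have slope $\nu'$. It follows that $P_G(\lambda)=P_G(\nu')$, and so $P_H(\lambda)=P_H(\nu')$. Our reduction of $E_H$ is therefore the canonical one.
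\end{proof}

\subsection{Maximal parabolic subgroups}\label{levels}

Let $G$ be simple and adjoint, let $\alpha$ be a simple root with fundamental coweight $\lambda$, and let $m_\alpha$ be the coefficient of $\alpha$ in the highest root. We put
$$Q_\alpha=P_G(\lambda),\qquad M=L_G(\lambda),\qquad U=U_G(-\lambda).$$
Thus $U$ is {\em opposite} to the unipotent radical of $Q_\alpha$, and $U\times Q_\alpha\ra G$ is an open immersion. The {\em level} of a root $\beta$ of $U$ is $\ell(\beta)=-\langle\beta,\lambda\rangle\in\{1,\ldots,m_\alpha\}$. Writing $U$ as the product of its root subgroups in a fixed order, we get coordinates $u_\beta$ on $U$. Conjugation by $\lambda(s)$ multiplies $u_\beta$ by $s^{-\ell(\beta)}$.

The roots of level $\geq j$ define a normal subgroup $U_j\subset U$. The quotient $\fu_j=U_j/U_{j+1}$ is central in $U/U_{j+1}$ and is a linear representation of $M$. We have $\Lie U\cong\bigoplus_j\fu_j$, and $\fu_1$ has highest weight $-\alpha$. Simple roots are numbered as in \cite{Bou}.

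\section{Higher order deformations of the canonical reduction}

Let $n\geq2$. An {\em $n$-deformation} of a section $\sigma$ of $E/P\ra X$ is a section over $X\times\Spec k[t]/(t^n)$ which equals $\sigma$ modulo $t$ and differs from the constant section modulo $t^2$. The bundle $E$ itself is not deformed. Behrend's conjecture says that the canonical reduction has no $2$-deformation.

\begin{prop}\label{maximal}
Let $G$ be simple and adjoint, let $E_P$ be the canonical reduction of $E$, and suppose that $P\subset Q=Q_\alpha$. If the induced section of $E/Q$ has an $n$-deformation, then $n\leq m_\alpha$.
\end{prop}

\begin{proof}
Suppose that $n>m_\alpha$. The bundle $E_Q=E_P\times^PQ$ is Zariski locally trivial, as $Q$ is connected and $X$ is a curve over $k$. We trivialize it on finitely many affine open sets $X_i$, with transition functions $g_{ij}\in Q(\cO(X_{ij}))$. Their images $\bar g_{ij}$ in $M$ define the Levi bundle $E_M$.

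The deformation takes its values in the open cell $U\subset G/Q$. So it is given by elements $u_i\in U(\cO(X_i)[t]/(t^n))$, congruent to $1$ modulo $t$, such that $u_i^{-1}g_{ij}u_j$ lies in $Q$. We lift the coordinates $u_{i,\beta}$ to polynomials in $t$ and keep the same notation. Over $\cO(X_{ij})[[t]]$ the element $u_i^{-1}g_{ij}u_j$ lies in the open set $UQ$, because it does so modulo $t$. Hence
\begin{equation}\label{cocycle}
g_{ij}\,u_j=u_i\,v_{ij}\,g'_{ij},
\end{equation}
where $v_{ij}\in U$ is congruent to $1$ modulo $t^n$, and $g'_{ij}\in Q$ is congruent to $g_{ij}$ modulo $t$. Choose positive integers $a,b$ with
$$\frac ab=\min_{i,\beta}\frac{\mathrm{ord}_t(u_{i,\beta})}{\ell(\beta)} .$$
Some $u_{i,\beta}$ has order $1$, so $a\leq b$. We substitute $t=s^b$ and conjugate \eqref{cocycle} by $\lambda(s^a)$. All the factors remain regular at $s=0$, and their values there are as follows.
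\begin{itemize}
\item Both $g_{ij}$ and $g'_{ij}$ give $\bar g_{ij}$.
\item The $u_i$ give elements $w_i\in U(\cO(X_i))$, not all equal to $1$, by the choice of $a/b$.
\item The $v_{ij}$ give $1$, since their coordinates now vanish to order at least $bn-am_\alpha>0$.
\end{itemize}
Thus $\bar g_{ij}w_j=w_i\bar g_{ij}$, and the $w_i$ define a section $w\neq1$ of $E_M(U)$. This is an automorphism of $E_0=E_M\times^MG$. It does not preserve the reduction $E_M\times^MQ$, since $U\cap Q=1$.

Now extend the structure group of $E_P$ along the homomorphism $P\ra P\cap M\subset P$ obtained from the projection $Q\ra M$. The result is a reduction of $E_0$ to $P$ with the same Levi bundle as $E_P$, so it is canonical. It induces $E_M\times^MQ$, which must therefore be preserved by $w$. This is a contradiction.
\end{proof}

\begin{thm}\label{jets}
Let $G$ be any connected reductive group. If the canonical reduction of a $G$-bundle has an $n$-deformation, then $n\leq m(G)$.
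\end{thm}

\begin{proof}
We may assume that $G$ is simple and adjoint. The groups $\tC_n$, $\tG_2$ and $\tF_4$ are folded subgroups of $\tA_{2n-1}$, $\tD_4$ and $\tE_6$, which have the same values of $m(G)$. By Lemma \ref{subgroup} an $n$-deformation for the subgroup gives one for the larger group. So we may assume that $G$ is simply laced or of type $\tB_r$ with $r\geq3$. Then $m(G)=\max_\alpha m_\alpha$. The map $G/P\ra\prod_{Q_\alpha\supset P}G/Q_\alpha$ is a closed immersion, so the deformation remains non-constant modulo $t^2$ in some $E/Q_\alpha$. We conclude by Proposition \ref{maximal}.
\end{proof}

\section{Rationality of the canonical reduction over $K^{1/q}$}

Note that the $p$-part $q$ of $d(G)$ is the largest power of $p$ not exceeding $m(G)$.

\begin{thm}\label{bound}
Let $K$ be a field of characteristic $p$, let $X$ be a smooth projective geometrically connected curve over $K$ and let $G$ be a connected reductive group over $K$. The canonical reduction of any $G$-bundle $E$ on $X$ is defined over $K^{1/q}$.
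\end{thm}

\begin{proof}
Put $k=\bar K$ and suppose that $K(E)$ has exponent $n=p^e>1$. Choose $a\in K(E)$ with $a^{n/p}\notin K$. Then $b_0=a^n$ lies in $K$ but not in $K^p$, so it belongs to a $p$-basis $(b_j)$ of $K$. We have
$$K(E)\subset K^{1/n}=K[T_j]/(T_j^n-b_j),\qquad a=T_0 .$$
Define a $K$-algebra homomorphism $K^{1/n}\ra k[t]/(t^n)$ by $T_0\mapsto a+t$ and $T_j\mapsto b_j^{1/n}$ for $j\neq0$. Its restriction to $K(E)$ gives a morphism
$$\Spec k[t]/(t^n)\lra\Spec K(E)\hookrightarrow\Par(E).$$
Modulo $t$ this is the canonical reduction of $E_k$. It is not constant modulo $t^2$, because $a$ is sent to $a+t$. So it is an $n$-deformation, and Theorem \ref{jets} gives $n\leq m(G)$. Hence $n$ divides $q$.
\end{proof}

\begin{cor}\label{families}
Let $X$ and $G$ be defined over $k$. Let $S$ be a normal variety and let $E$ be a $G$-bundle on $X\times S$ whose fibres lie in one Harder-Narasimhan stratum. Let $S^{1/q}$ be the normalization of $S$ in $k(S)^{1/q}$. Then the pull-back of $E$ to $X\times S^{1/q}$ has a parabolic reduction which is canonical on every fibre.
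\end{cor}

\begin{proof}
By \cite{S} Theorem 2.3.3 (a), the reductions which are canonical on every fibre are represented by a finite $S$-scheme $S'$. Theorem \ref{bound} gives an $S$-morphism $\Spec k(S)^{1/q}\ra S'$. It extends to $S^{1/q}$ by normality.
\end{proof}

\noindent
{\bf Remark.} Theorem \ref{bound} holds for any reductive group scheme over $X$, which is the setting of \cite{Be}. Indeed, over $\bar K$ the adjoint group scheme becomes an inner form on a connected finite \'etale cover of the curve. The canonical parabolic subgroup pulls back to the canonical one (\cite{Be} Corollary 7.4), and an $n$-deformation pulls back to an $n$-deformation. We do not know whether Corollary \ref{families} has an analogue, with the same $q$, for non-normal $S$.

\section{Twisting by infinitesimal automorphisms}

This section extends the argument of the last remark of \cite{H2}. Let $L\subset G$ be a Levi subgroup, and let $E_L$ be a semi-stable $L$-bundle whose slope $\nu$ satisfies $L=L_G(\nu)$. Put $P=P_G(\nu)$ and $U=U_G(-\nu)$. The canonical reduction $\sigma$ of $E_0=E_L\times^LG$ is then $E_L\times^LP$. We define a group functor $\Gamma=\Gamma(E_L)$ on $k$-algebras by
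$$\Gamma(A)=H^0(X_A,E_L(U)).$$

\begin{lem}\label{gamma}
The functor $\Gamma$ is a finite connected unipotent group scheme with Lie algebra $H^0(X,E_L(\Lie U))$. It acts on $E_0$, and the stabilizer of $\sigma$ is trivial.
\end{lem}

\begin{proof}
Since $E_L(U)$ is a closed subscheme of a vector bundle over $X$, the functor $\Gamma$ is an affine group scheme of finite type, with the stated Lie algebra. The weights of $\nu$ filter $U$ by normal subgroups whose quotients are representations of $L$. So $\Gamma$ has a filtration whose quotients embed in vector groups, and it is unipotent. It acts on $E_0$ through $E_L(U)\subset\Aut(E_0)$, and the stabilizer of $\sigma$ is trivial because $U\cap P=1$ as schemes. Uniqueness of the canonical reduction now gives $\Gamma(k)=1$.
\end{proof}

The {\em height} of $\Gamma$ is the smallest $h\geq 0$ such that $f^{p^h}=0$ for all $f$ in the maximal ideal of $k[\Gamma]$. The {\em order} of $\Gamma$ is $\dim k[\Gamma]$. It is at least $p^{\dim\Lie\Gamma}$.

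\begin{prop}\label{twist}
Let $h$ be the height of $\Gamma$.
\begin{itemize}
\item[(i)] There is a purely transcendental extension $K/k$ and a $G$-bundle $E$ on $X_K$ such that $[K(E):K]$ equals the order of $\Gamma$.
\item[(ii)] For $K=k(t)$ there is a $G$-bundle $E$ on $X_K$ such that $K(E)$ has exponent at least $p^h$.
\end{itemize}
\end{prop}

\begin{proof}
Let $T$ be a $\Gamma$-torsor over a field $K\supset k$, and put $E=T\times^\Gamma E_0$. This is a $G$-bundle on $X_K$ which becomes isomorphic to $E_0$ over $\bar K$. By Lemma \ref{gamma} the orbit map of $\sigma$ is a closed immersion $\Gamma\ra\Par(E_0)$. Twisting it gives a closed immersion $T\ra\Par(E)$, which sends the unique point of $T$ to the canonical reduction. So $K(E)$ is the residue field of $T$.

Embed $\Gamma$ in a group $\UU$ of upper unitriangular matrices and put $Y=\UU/\Gamma$. By Rosenlicht's theorem (\cite{Br} Theorem 1), a homogeneous variety under a split solvable group is a product of affine lines and punctured affine lines. Since the units of $k[\UU]$ are constant, $Y$ is an affine space. The generic fibre of the $\Gamma$-torsor $\UU\ra Y$ is $\Spec k(\UU)$, which gives (i) with $K=k(Y)$.

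For (ii) we may assume $h\geq1$. Let $p^e$ be the exponent of $k(\UU)$ over $k(Y)$. The maximal ideal of
$$k(\UU)\otimes_{k(Y)}k(\UU)\cong k(\UU)\otimes_kk[\Gamma]$$
is generated by the elements $a\otimes1-1\otimes a$, whose $p^e$-th powers vanish. Hence $e\geq h$. Choose $a\in k[\UU]$ with $a^{p^{e-1}}\notin k(Y)$. Then $b=a^{p^e}$ lies in $k(Y)$ and is integral over $k[Y]$. So it is a polynomial on $Y$, and it is not a $p$-th power. Thus $db\neq0$, and there is a line $\Spec k[t]\subset Y$ on which $b$ has non-zero derivative. Let $T$ be the fibre of $\UU\ra Y$ over the generic point of this line. Its residue field contains a $p^e$-th root of an element of $k(t)\setminus k(t)^p$, so it has exponent at least $p^e$.
\end{proof}

We shall use this with $L=M$ as in section \ref{levels}. The slope of an $M$-bundle is a multiple of $\lambda$, and it is a positive multiple if and only if $\deg E_M(\fu_1)<0$. In that case the two meanings of $U$ agree.

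\section{Bundles for $\tG_2$, $\tF_4$ and $\tE_8$}

From now on $X$ has genus $g\geq2$. Let $F:X\ra X$ be the absolute Frobenius map and put $B=F_*\cO_X/\cO_X$. For a line bundle $N$, the bundle $F_*N$ has rank $p$ and degree $\deg N+(p-1)(g-1)$, and it is stable (\cite{LP} Proposition 1.2). The bundle $B$ has rank $p-1$ and slope $g-1$, and it is stable too (\cite{Jo} Theorem 1.1).

\bigskip

We obtain $M$-bundles from vector bundles as follows. Suppose that $G$ is adjoint and that $M$ has the same root system as a product $\widetilde M$ of general linear groups. The simple roots of $G$ form a basis of its character lattice. So we can define a morphism of root data by matching the simple roots of $M$ with those of $\widetilde M$, and by sending $-\alpha$ to any weight of $\widetilde M$ having the same pairings with the simple coroots. This morphism comes from a homomorphism $\widetilde M\ra M$ inducing an isomorphism of adjoint groups (\cite{Ja} II.1.14). A tuple of semi-stable vector bundles then gives a semi-stable $M$-bundle.

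\bigskip

We consider three cases, with $\widetilde M=\GL(V)\times\GL(W)$, $\dim V=p$ and $\dim W=p-1$.
$$
\begin{array}{c|c|c|c|c|c}
G&p&\alpha&\text{type of }M&\dim\fu_1&\fu_1\\ \hline
\tG_2&2&\alpha_2&\tA_1&4&\Hom(\Sym^3V,W)\\
\tF_4&3&\alpha_2&\tA_2\times\tA_1&12&\Hom(\Sym^2V,W)\\
\tE_8&5&\alpha_5&\tA_4\times\tA_3&40&\Hom(\Lambda^2V,W)
\end{array}
$$
We send $-\alpha$ to the highest weight of the representation in the last column. That representation is irreducible in characteristic $p$ and has the same dimension as $\fu_1$, so it is indeed isomorphic to $\fu_1$. The first case of the next proposition is essentially Heinloth's example (\cite{H2} section 5).

\begin{prop}\label{heightone}
In each of the three cases, let $N$ be a line bundle with $\deg N<(g-1)/p$. There is a semi-stable $M$-bundle $E_M$ with $\deg E_M(\fu_1)<0$ and $\dim\Lie\Gamma(E_M)\geq h^0(N)$.
\end{prop}

\begin{proof}
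For $p=2$ and $p=3$ take $V=F_*\cO_X$, of slope $(p-1)(g-1)/p$. Multiplication, followed by the projection $F_*\cO_X\ra B$, gives non-zero maps $\Sym^3V\ra B$ and $\Sym^2V\ra B$ respectively.

For $p=5$ choose a line bundle $\kappa$ with $\kappa^2=\Omega_X$ and take $V=F_*(\kappa^{-1})$, of slope $3(g-1)/5$. The Wronskian $f\wedge f'\mapsto f\,df'-f'df$ defines an $\cO_X$-linear map
$$\Lambda^2V\lra F_*(\kappa^{-2}\otimes\Omega_X)=F_*\cO_X .$$
In a local coordinate $z$ and a local trivialization of $\kappa$, it sends $1\wedge z$ to $dz$ and $1\wedge z^2$ to $2z\,dz$. So it has rank at least $2$, and the induced map $\Lambda^2V\ra B$ is non-zero.

In all three cases the source of the map to $B$ has slope $(p+1)(g-1)/p$. Let $E_M$ be given by the stable bundles $V$ and $W=B\otimes N$. Then $E_M(\fu_1)$ has slope $\deg N-(g-1)/p<0$ and contains $N$ as a subsheaf. Finally $H^0(X,E_M(\fu_1))$ is a direct summand of $\Lie\Gamma(E_M)$.
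\end{proof}

\section{An $\tE_7$-bundle in characteristic two}

In this section $p=2$, and we construct a bundle whose group $\Gamma$ has height at least two. We start from an infinitesimal deformation for the subgroup of type $\tD_4$, similar to the one in \cite{P} section 5. By Theorem \ref{jets} it is obstructed at second order. We then choose the rest of the $\tE_7$-bundle so that the obstruction disappears.

\subsection{The obstruction class}

Let $G$ be adjoint of type $\tE_7$ and let $\alpha=\alpha_4$. We take $\widetilde M=\GL(2)\times\GL(3)\times\GL(4)$, with diagonal characters $a_i$, $b_i$, $c_i$, and define $\widetilde M\ra M$ by
\begin{gather*}
\alpha_2=a_1-a_2,\qquad \alpha_3=b_1-b_2,\qquad \alpha_1=b_2-b_3,\\
\alpha_5=c_1-c_2,\qquad \alpha_6=c_2-c_3,\qquad \alpha_7=c_3-c_4,\\
-\alpha_4=a_1+b_1+c_1 .
\end{gather*}
The representations $\fu_1$ and $\fu_2$ have dimensions $24$ and $18$. The highest weight of $\fu_2$ is
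$$-(\alpha_2+\alpha_3+2\alpha_4+\alpha_5)=a_1+a_2+b_1+b_2+c_1+c_2 .$$
So if $E_M$ is given by vector bundles $V_2,V_3,V_4$ of ranks $2,3,4$, then
$$E_M(\fu_1)=V_2\otimes V_3\otimes V_4,\qquad E_M(\fu_2)=\det V_2\otimes\Lambda^2V_3\otimes\Lambda^2V_4 .$$

Let $W_3\subset V_3$ and $W_4\subset V_4$ be rank-$2$ subbundles, and put
$$\Delta=\det W_3\otimes\det W_4,\qquad \cL=\det V_2\otimes\Delta\subset E_M(\fu_2).$$
The determinant is a non-degenerate $\Delta$-valued quadratic form on $W_3\otimes W_4$. Let $x:V_2^*\ra W_3\otimes W_4$ be a homomorphism, which we also view as a section of $E_M(\fu_1)$. Consider the local $\Delta$-valued bilinear forms $y$ on $V_2^*$ satisfying
\begin{equation}\label{lift}
y(v,v)=\det x(v).
\end{equation}
They form a torsor under the sheaf $\cL$ of alternating forms. We denote its class by $o(x)\in H^1(X,\cL)$.

\begin{lem}\label{obstruction}
If $o(x)$ maps to zero in $H^1(X,E_M(\fu_2))$, then $x$ lifts to a section of $E_M(U/U_3)$.
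\end{lem}

\begin{proof}
Let $U'\subset U$ be generated by the root subgroups of $U$ belonging to the subsystem $\tD_4$ spanned by $\alpha_2,\ldots,\alpha_5$. There are eight of level one and one of level two. Let $R\subset\widetilde M$ be the parabolic subgroup fixing the first coordinate planes of $k^3$ and $k^4$. The subbundles $W_3$, $W_4$ reduce the structure group to $R$. The unipotent radical of $R$ centralizes $U'$. Indeed, a positive combination of one of its roots and a root of $U'$ has a positive coefficient at $\alpha_1$ or $\alpha_6$ and a negative one at $\alpha_4$, so it is not a root. The root subgroups of $\pm\alpha_7$ also centralize $U'$, and the roots of $U'$ do not involve $b_3,c_3,c_4$. So $R$ acts on $U'$ through its quotient $\GL(2)^3$, which corresponds to $(V_2,W_3,W_4)$. We obtain a subgroup scheme $\mathcal U'\subset E_M(U)$.

We compute $\mathcal U'$ in the adjoint group of type $\tD_4$. We realize this group by projective similitudes of
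$$V_2^*\oplus(W_3\otimes W_4)\oplus(V_2\otimes\Delta),$$
with the $\Delta$-valued quadratic form $(v,w,v')\mapsto\langle v,v'\rangle+\det w$. The natural action of $\GL(2)^3$ gives the above formulae for $\alpha_2,\ldots,\alpha_5$, and the parabolic subgroup attached to $\alpha_4$ is the stabilizer of the isotropic plane $V_2^*$. Hence $\mathcal U'$ acts simply transitively on the isotropic planes which are graphs of maps
$$(x,y):V_2^*\lra(W_3\otimes W_4)\oplus(V_2\otimes\Delta).$$
Such a graph is isotropic if and only if \eqref{lift} holds. The component of level one is $x$, and the root subgroup of level two adds alternating forms to $y$.

So $o(x)$ is the class of the $\cL$-torsor of lifts of $x$ to $\mathcal U'$. Its push-out to $E_M(\fu_2)$ is the torsor of lifts of $x$ to $E_M(U/U_3)$.
\end{proof}

\subsection{A meromorphic splitting of Frobenius}

In characteristic two $B$ is a line bundle with $B^2=\Omega_X$, and $\det F_*N=B\otimes N$ for every line bundle $N$ (see \cite{P} section 4.1). For the rest of this section we assume that
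\begin{equation}\label{hyp}
g\geq3,\quad\text{or}\quad g=2\text{ and }\mathrm{Pic}(X)\text{ has an element of order }2 .
\end{equation}

\begin{lem}\label{splitting}
There are an effective divisor $D_1$ of degree $g-2$, a reduced effective divisor $D$ of degree $g-1$, and an $\cO_X$-linear map $\rho:F_*\cO_X\ra\cO_X(D_1+D)$ extending the natural inclusion of $\cO_X$.
\end{lem}

\begin{proof}
If $g=2$, let $N$ be a line bundle of order $2$. If $g\geq3$, choose distinct points $z_1,z_2$ such that $\Omega_X(z_1+z_2)$ is not of the form $\cO_X(2g\cdot z)$ with $z\in X$. This is possible, because the former line bundles fill a surface in $\mathrm{Pic}(X)$ and the latter at most a curve. Then choose $N$ with $N^2=\cO_X(-z_1-z_2)$.

In both cases the inclusion $F^*N=N^2\ra\cO_X$ is not the square of a map $N\ra\cO_X$. So its adjoint $j:N\ra F_*\cO_X$ induces a non-zero map $N\ra B$. Let $D_0$ be the divisor of zeros of this map. Then $f\mapsto f\wedge j$ defines a map
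$$F_*\cO_X\lra B\otimes N^{-1}=\cO_X(D_0)$$
which extends the inclusion of $\cO_X$. It remains to arrange that $D_0\leq D_1+D$.

If $g=2$, then $\deg D_0=1$, and we take $D_1=0$ and $D=D_0$. If $g\geq3$, then $\deg D_0=g$ and $\cO_X(2D_0)=\Omega_X(z_1+z_2)$. So $D_0$ contains two distinct points $z',z''$. We take $D_1=D_0-z'-z''$, and for $D$ any reduced divisor of degree $g-1$ containing $z'$ and $z''$.
\end{proof}

\subsection{The three vector bundles}

\begin{prop}\label{bundles}
There are semi-stable bundles $V_2,V_3,V_4$ of ranks $2,3,4$ and degrees $0,-2,2$, such that $E_M(U/U_3)$ has a section with non-zero image in $E_M(\fu_1)$.
\end{prop}

\begin{proof}
{\em The bundle $V_2$ and the section $x$.} Choose line bundles $N_3$ and $N_4$ of degrees $-g-1$ and $-g$, and put
$$W_3=F_*N_3,\qquad W_4=(F_*N_4)^* .$$
These are stable of degrees $-2$ and $1$, and $\Delta=N_3\otimes N_4^{-1}$ has degree $-1$. Define $V_2$ by $V_2^*=F_*(\Delta(-D_1))$. It is stable of degree $0$, so $\deg\cL=-1$. Multiplication gives a non-zero map
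$$x:F_*(\Delta(-D_1))\lra\sHom(F_*N_4,F_*N_3)=W_3\otimes W_4 .$$
The determinant of multiplication by $f$ is the norm of $f$, and the norm of the absolute Frobenius map is the identity. So $\det x(f)=f$ for local sections $f$ of $\Delta(-D_1)$.

The product $ff'$ of two such sections lies in $F_*F^*(\Delta(-D_1))=F_*\cO_X\otimes\Delta(-D_1)$. Hence $y(f,f')=(\rho\otimes1)(ff')$ is a bilinear form on $V_2^*$ with values in $\Delta(D)$, and $y(f,f)=f$. This is a global solution of \eqref{lift} with poles on $D$, so $o(x)$ vanishes in $H^1(X,\cL(D))$. By the exact sequence $0\ra\cO_X(-D)\ra\cO_X\ra\cO_D\ra0$, the class $o(x)\in\Ext^1(\cO_X,\cL)$ is the pull-back of a class
$$o'\in\Ext^1(\cO_D,\cL).$$

\medskip

{\em The bundle $V_3$.} Put $W_3^+=F_*(N_3(D))$. Since $D$ is reduced, $W_3^+/W_3\cong\cO_D$. We fix such an isomorphism and define $V_3$ as the fibre product
\begin{equation}\label{fibre}
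V_3=W_3^+\times_{\cO_D}\cO_X .
\end{equation}
It is an extension
$$0\lra W_3\lra V_3\lra\cO_X\lra0$$
of degree $-2$. The extension does not split, because $\deg N_3(D)=-2$ and so $H^0(X,W_3^+)=0$. A line subbundle of $V_3$ of degree $\geq0$ cannot lie in $W_3$, so it would split the extension. A map from $V_3$ to a line bundle of degree $\leq-1$ vanishes on the stable bundle $W_3$ of slope $-1$, and then also on $\cO_X$. Hence $V_3$, which has slope $-2/3$, is stable.

\medskip

{\em The bundle $V_4$.} The dual of a rank-$2$ bundle is a twist of that bundle. By the projection formula we can therefore write $W_4=F_*N_4'$ for some line bundle $N_4'$. Put
$$W_4'=\cL^{-1}\otimes F_*(N_4'\otimes N_3(D)),\qquad \cT=\sHom(W_4,\cL\otimes W_4').$$
The bundle $W_4'$ is stable of degree $2+(1-2)=1$. Multiplication gives an injection $W_3^+\ra\cT$. As $\Ext^2$ vanishes on a curve, the restriction map $\Ext^1(\cT,\cL)\ra\Ext^1(W_3^+,\cL)$ is surjective. So there is a class
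$$\xi\in\Ext^1(\cT,\cL)=\Ext^1(W_4',W_4)$$
whose restriction to $W_3^+$ is the pull-back of $o'$ under $W_3^+\ra\cO_D$. Let
$$0\lra W_4\lra V_4\lra W_4'\lra0$$
be the extension with class $\xi$. It is semi-stable of degree $2$, since both ends are stable of slope $1/2$.

\medskip

{\em Vanishing of the obstruction.} The subbundle $W_4\wedge V_4\subset\Lambda^2V_4$ is an extension of $W_4\otimes W_4'$ by $\det W_4$. It is obtained by tensoring the last sequence with $W_4$ and pushing out along $W_4\otimes W_4\ra\det W_4$. Therefore $\cS=\det V_2\otimes\det W_3\otimes(W_4\wedge V_4)$ is the extension
$$0\lra\cL\lra\cS\lra\cT\lra0$$
with class $\xi$. Since $\Lambda^2V_3=V_3^*\otimes\det W_3$, we have
$$\cL\subset\sHom(V_3,\cS)\subset E_M(\fu_2),$$
where the first inclusion is induced by $V_3\ra\cO_X$ and $\cL\ra\cS$. So the image of $o(x)$ in $\Ext^1(V_3,\cS)$ is found by pulling back to $V_3$ and then pushing out to $\cS$.

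By \eqref{fibre}, the maps $V_3\ra\cO_X\ra\cO_D$ and $V_3\ra W_3^+\ra\cO_D$ coincide. Hence the pull-back of $o(x)$ to $V_3$ equals the pull-back of $\xi$ under $V_3\ra W_3^+\ra\cT$. But the push-out of $\xi$ along $\cL\ra\cS$ is zero. So $o(x)$ vanishes in $\Ext^1(V_3,\cS)$, and therefore in $H^1(X,E_M(\fu_2))$. We conclude by Lemma \ref{obstruction}.
\end{proof}

\begin{prop}\label{heighttwo}
The $M$-bundle $E_M$ of Proposition \ref{bundles} is semi-stable with $\deg E_M(\fu_1)<0$, and $\Gamma(E_M)$ has height at least $2$. It lifts to the corresponding Levi subgroup of the simply connected group of type $\tE_7$, and the lift has the same group $\Gamma$.
\end{prop}

\begin{proof}
The $V_i$ are semi-stable, and $E_M(\fu_1)$ has slope $0-\frac23+\frac12=-\frac16$.

Conjugation by $\lambda(t)^{-1}$ multiplies $u_\beta$ by $t^{\ell(\beta)}$. So it extends to an $M$-equivariant endomorphism $\delta$ of the group scheme $U$ over $k[t]$. Over $A=k[t]/(t^3)$ the endomorphism $\delta$ kills $U_3$, and so it defines a homomorphism $(U/U_3)_A\ra U_A$. Applying this to the section of Proposition \ref{bundles}, we get a point $\gamma\in\Gamma(A)$ whose image in $H^0(X,E_M(\fu_1))\otimes A$ is $tx$. A linear form on $H^0(X,E_M(\fu_1))$ with value $1$ on $x$ gives an element $f$ of the maximal ideal of $k[\Gamma]$ with $f(\gamma)=t$. Thus $f^2\neq0$.

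For the last assertion, reduce $(V_2,V_3,V_4)$ to a Borel subgroup. It suffices to lift the resulting bundle for the maximal torus of $G$. As $\mathrm{Pic}^0(X)$ is divisible, this is possible if its degree lies in the coroot lattice, which has index $2$ in the coweight lattice. The degrees of the $V_i$ are even, so this degree is twice a coweight modulo the coroots of $M$, as required. Finally, the central isogeny induces an isomorphism on $U$.
\end{proof}

\section{Optimality of the bound}

\begin{thm}\label{sharp}
Let $G$ be a connected reductive group over $k$ and let $q$ be the $p$-part of $d(G)$.
\begin{itemize}
\item[(i)] Let $X$ be a curve of genus $g\geq2$ over $k$. If $q=4$, assume \eqref{hyp}. Then for $K=k(t)$ there is a $G$-bundle $E$ on $X_K$ with $K(E)=k(t^{1/q})$.
\item[(ii)] If $q>1$, then for every $r$ there are a curve $X$ over $k$, a purely transcendental extension $K/k$ and a $G$-bundle $E$ on $X_K$ with $[K(E):K]>p^r$.
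\end{itemize}
\end{thm}

\begin{proof}
We may assume $q>1$. By Theorem \ref{bound}, for (i) it suffices to find a bundle over $k(t)$ of exponent at least $q$.

Suppose first that $(G,p)$ is $(\tG_2,2)$, $(\tF_4,3)$ or $(\tE_8,5)$, so that $q=p$. Proposition \ref{heightone} with $N=\cO_X$ gives a non-trivial group $\Gamma$, and (i) follows from Proposition \ref{twist} (ii). For (ii), let $X$ be hyperelliptic of genus $g>2pr+1$ and let $N$ be the $r$-th power of the hyperelliptic line bundle. Then $\deg N=2r<(g-1)/p$ and $h^0(N)\geq r+1$. So $\Gamma$ has order at least $p^{r+1}$, and Proposition \ref{twist} (i) applies. For the simply connected group $\tE_7$ and $p=2$, part (i) follows from Propositions \ref{heighttwo} and \ref{twist} (ii).

In general we may replace $G$ by the simply connected cover of a simple factor with the same value of $m(G)$, since extension of the structure group from this cover to $G$ does not change $K(E)$. By Lemma \ref{subgroup}, neither does extension from a folded subgroup or from the derived group of a Levi subgroup. These subgroups are again simply connected.

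If $p=2$, we have $\tG_2\subset\Spin(7)\subset\Spin(8)$, and both subgroups are folded in $\Spin(8)$. So a $\tG_2$-bundle and the two bundles it induces have the same field $K(E)$. The groups $\tB_n$ ($n\geq3$) and $\tF_4$ have a Levi subgroup of type $\tB_3$, and the groups $\tD_n$ ($n\geq4$), $\tE_6$, $\tE_7$, $\tE_8$ have one of type $\tD_4$. This proves (ii), and also (i) when $q=2$. When $q=4$ we use the Levi subgroup of type $\tE_7$ in $\tE_8$. If $p=3$, we use the folded subgroup $\tF_4\subset\tE_6$ and the Levi subgroups of type $\tE_6$ in $\tE_7$ and $\tE_8$. If $p=5$, the only group to consider is $\tE_8$.
\end{proof}

\noindent
{\bf Remark.} The case $q=1$ accounts for the original form of Behrend's conjecture. If $q=1$, then Theorem \ref{bound} and Proposition \ref{twist} force every group $\Gamma(E_L)$ to be trivial. Hence $E_L(\Lie U)$ has no sections, and neither has $E_P(\mathfrak g/\mathfrak p)$, of which it is an associated graded bundle. If $q>1$, the bundles of Theorem \ref{sharp} violate the conjecture, by the proof of Theorem \ref{bound}.

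\bigskip

\noindent
{\bf Remark.} We do not know whether the exponent $4$ occurs on curves of genus $2$ and $2$-rank $0$.

\end{document}
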